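\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ft}{\mathfrak t}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[The second Betti number of $3$-Sasakian manifolds]{The second Betti number of $3$-Sasakian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

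\begin{abstract}
Compact $3$-Sasakian manifolds of dimension seven can have any second Betti number. We prove that this happens in no other dimension: for every $n\geq2$ the second Betti number of a compact $3$-Sasakian manifold of dimension $4n+3$ is bounded by a constant depending only on $n$. No symmetry, regularity or volume assumption is made. The proof rests on a structure theorem which holds in dimension seven as well. The cone over any compact $3$-Sasakian manifold carries a Hamiltonian action of a complex torus, defined up to finite monodromy, whose general orbits are cut out by holomorphic functions of bounded degree. The torus is non-trivial whenever the volume is small. Applications to isolated symplectic singularities and to $3$-quasi-Sasakian manifolds are given.
\end{abstract}

\maketitle

\section{Introduction}
The class of $3$-quasi-Sasakian manifolds contains both the $3$-Sasakian and the $3$-cosymplectic ones. Cappelletti Montano, De Nicola and Dileo \cite{cdd} proved that a manifold in this class is either $3$-cosymplectic or, up to scale, locally the product of a $3$-Sasakian and a hyper-K\"ahler manifold. The search for topological obstructions, with which their paper ends, thus leads to the two factors. Here we deal with the $3$-Sasakian one.

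Galicki and Salamon \cite{gs} showed that the odd Betti numbers of a compact $3$-Sasakian manifold vanish below the middle dimension. The even ones are much less understood. For regular structures one has $b_2\leq1$ by LeBrun and Salamon \cite{ls}, and according to the recent preprints \cite{oai,hlw} all regular structures are homogeneous. In contrast, Boyer, Galicki, Mann and Rees \cite{bgmr} constructed $3$-Sasakian $7$-manifolds with arbitrary second Betti number as reductions of spheres by tori. Boyer, Galicki and Mann \cite{bgm} then found, by a count modulo $2$, that in higher dimensions the smooth toral reductions of spheres have bounded $b_2$. By a theorem of Bielawski \cite{bielawski} this covers all toric $3$-Sasakian manifolds (see also \cite{bg}). One is left with the question whether dimension seven is exceptional for $3$-Sasakian geometry, or only for this construction. To our knowledge, no bound for the second Betti number of general $3$-Sasakian manifolds was available in any dimension greater than seven. The boundedness theorems of Namikawa \cite{namfinite} and of Xu and Zhuang \cite{xzbound} require a bound on the weights of the cone or a lower bound on the volume, and both conditions fail already for the toric examples.

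In this paper we answer the question. We prove that \emph{for every $n\geq2$ there is a constant $b(n)$ such that $b_2(M)\leq b(n)$ for every compact $3$-Sasakian manifold $M$ of dimension $4n+3$} (Theorem \ref{main}). To do so we describe how $3$-Sasakian manifolds of a fixed dimension can escape from a bounded family. We show that \emph{the cone over $M$ always carries a Hamiltonian action of a complex torus, defined up to finite monodromy, whose general orbits are separated by holomorphic functions of degree bounded in terms of $n$} (Theorem \ref{jordan}). The torus is non-trivial if the volume of $M$ is small, whether or not $M$ has Killing fields other than the Reeb ones. This may be regarded as an analogue of Jordan's theorem on finite linear groups. The structure we find is modelled on that of the Coulomb branches of \cite{bfn}, where the tori are Lagrangian and the monodromy is the Weyl group.

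The paper is organized as follows. In \S2 we recall the results of birational geometry that we need, chiefly three theorems of Birkar, and we derive uniform degree estimates from the twistor lines. In \S3 we construct the torus fibration, both on the cone and on its Poisson deformations. In \S4 we study the space of orbits. We show that a large open part of it depends on a bounded number of parameters, and that there the tori degenerate only along level sets of the moment map, which we call walls. In \S5 we take a deformation with very general period. If $b_2(M)$ were large, many walls would meet pairwise, and the count modulo $2$ of \cite{bgm} would produce singularities in complex codimension four. This is impossible if the cone has complex dimension at least six. The section ends with the applications.

\section{Preliminaries}
A Riemannian manifold $M$ of dimension $4n+3$ is \emph{$3$-Sasakian} if its metric cone is hyper-K\"ahler. We always assume that $M$ is compact and connected and that $n\geq1$, and we put $m=n+1$ and $d=2m$. \emph{A quantity is called bounded if it is bounded by a function of $n$.}

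Fix one of the complex structures of the cone. After adding the vertex $0$ we obtain a normal affine variety $X$ of dimension $d$ (cf. \cite{bg}). The Reeb vector fields generate an action of $Sp(1)$, so that the dilations extend to an action of $\C^*$. It defines a grading $\OO(X)=R=\bigoplus_{k\geq0}R_k$, with $R_0=\C$, for which the holomorphic symplectic form $\omega$ has weight $2$. The variety $X$ is smooth outside $0$ and has symplectic singularities \cite{beauville}; it is Gorenstein and terminal.

By a \emph{valuation} of a function field we mean a positive rational multiple of the order of vanishing along a prime divisor $E$ on a normal model. It is \emph{normalized} if the multiple is $1$. In this case let $z$ be a local equation of $E$. For a rational form $\alpha$ we denote by $v(\alpha)$ the largest $j$ such that $z^{-j}\alpha$ has at most a logarithmic pole along $E$. For polyvector fields we use the dual bundle $T(-\log E)$. These orders are extended to all valuations by homogeneity. The following properties are immediate in local coordinates.
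\begin{enumerate}
\item[(V1)] The order of a wedge product or of a contraction is at least the sum of the orders. For a function $g$ one has $v(dg)\geq v(g)$, with equality if $v(g)\neq0$.
\item[(V2)] If $\alpha$ comes from a subfield, then $v(\alpha)$ is at least the order of $\alpha$ for the restricted valuation (zero if the restriction is trivial). Equality holds for finite extensions.
\item[(V3)] If $v$ is normalized, a polyvector field regular along $E$ has order at least $-1$.
\end{enumerate}
A form is \emph{logarithmic} if all its orders are non-negative. By Deligne \cite{deligne}, a non-zero logarithmic form is closed, and its cohomology class is non-zero on every smooth dense Zariski open set on which it is regular. A valuation $w$ of a field $\F$ has a \emph{Gauss extension} $\hat w$ to $\F(x_1,\dots,x_r)$, given by $\hat w(\sum g_\chi x^\chi)=\min w(g_\chi)$. A logarithmic frame for $w$, together with the forms $\dlog x_i$, is a logarithmic frame for $\hat w$.

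We use the standard language of the minimal model program \cite{kollar}. An \emph{lc place} of a log canonical (lc) pair is a normalized valuation of log discrepancy zero. Extractions of divisors, minimal models and Mori fibre spaces are provided by \cite{bchm}. In particular, on a $\Q$-factorial variety of Fano type one can run a minimal model program for any effective divisor, at the end of which the divisor is semiample. Varieties of Fano type are rationally connected \cite{zhang}.

\begin{theorem}[Birkar]\label{birkar}
Fix a dimension $e$ and $\epsilon>0$.
\begin{enumerate}
\item[(i)] \cite[Theorem 1.7]{birkar1} There is $N=N(e)$ with the following property. If $(Z,\Theta)$ is a projective klt pair of dimension $e$, with coefficients of the form $1-1/j$ and with $-(K_Z+\Theta)$ ample, then there is $\Theta^+\geq\Theta$ such that $(Z,\Theta^+)$ is lc and $N(K_Z+\Theta^+)\sim0$.
\item[(ii)] \cite[Theorem 1.1]{birkar2} The $\epsilon$-lc Fano varieties of dimension $e$ form a bounded family.
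\item[(iii)] \cite[Theorem 1.1]{birkar3} There is $q_0=q_0(e,\epsilon)$ with the following property. If $D$ is a nef and big integral divisor on an $\epsilon$-lc projective variety $B$ of dimension $e$, and $D-K_B$ is pseudo-effective, then $|qD|$ defines a birational map for all $q\geq q_0$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.5]{gkkp}}]\label{extension}
Let $(U,D)$ be an lc pair, with $D$ reduced. If a rational form $\alpha$ is regular in codimension one, except for logarithmic poles along $D$, then $v(\alpha)\geq0$ for every valuation $v$ with centre on $U$.
\end{theorem}

We now return to the cone $X$. Let $s\colon\Y\to\C$ be a flat family of affine Poisson varieties with $s^{-1}(0)=X$. Suppose that the action of $\C^*$ extends to $\Y$ with positive weights, so that $s$ has weight $1$ and the bracket has weight $-2$. We call $Y=s^{-1}(1)$ a \emph{deformation} of $X$. Thus $\Y\setminus X=Y\times\C^*$. The ring $P=\OO(Y)$ is filtered by the spaces $P_k$ of restrictions of functions of weight $k$, and
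\[
P_k/P_{k-1}=R_k,\qquad \{P_k,P_l\}\subset P_{k+l-2}.
\]
The product family gives $Y=X$ and $P_k=R_0\oplus\dots\oplus R_k$.

Every orbit in $\Y$ has $0$ in its closure. Hence $\Y$ is normal and Gorenstein, $(\Y,X)$ is plt by inversion of adjunction, and $Y$ has finitely many singular points. The map $s$ is smooth on
\[
\Y^\circ=(X\setminus0)\cup(Y_\reg\times\C^*).
\]
The $m$-th power of the Poisson bivector $\Pi$ is a homogeneous section of the relative anticanonical bundle without zeros on $X$, hence without zeros. So $Y_\reg$ has a symplectic form, again denoted by $\omega$.

The quotient $\bar Y=(\Y\setminus0)/\C^*$ is the union of $Y$ and of the twistor space $Z=\operatorname{Proj}R$. Let $v_Z$ be the normalized valuation of $Z$, let $\nu$ be the order of the generic stabilizer of $\C^*$ on $X$, and put $L=\frac1\nu Z$. Then $L$ is ample and $H^0(\bar Y,\lfloor kL\rfloor)=P_k$. At the generic point of $X$, the bundle $\Omega^1_{\Y/\C}$ is the pull-back of $\Omega^1_{\bar Y}(\log Z)$. Hence, for a regular form $\alpha$ on $Y_\reg$, the relative form $s^k\alpha$ is regular on $\Y^\circ$ if and only if $v_Z(\alpha)\geq-k/\nu$. We then say that $\alpha$ has \emph{degree at most $k$}. Since $s^2\omega$ is regular and non-degenerate on $\Y^\circ$,
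\begin{equation}\label{infinity}
v_Z(\omega^j)=-2j/\nu,\qquad v_Z(\Pi^j)=2j/\nu\qquad(1\leq j\leq m).
\end{equation}
In particular $K_{\bar Y}+Z\sim-dL$, and $\bar Y$ is a klt Fano variety.

The next lemma is a form of the usual multiplicity estimate along very free rational curves.

\begin{lemma}\label{twistor}
Let $Y$ be a deformation of $X$. There is an additive integer valued function $\deg$ on the divisors of $Y$, positive on prime divisors, with the following properties.
\begin{enumerate}
\item[(i)] If a non-zero regular $p$-form on $Y_\reg$, $p\geq0$, has degree at most $k$, then its divisor of zeros $D$ satisfies $\deg D\leq k-p$. In particular $k\geq p$.
\item[(ii)] If $D$ is effective of degree $q$, the rational functions on $\bar Y$ with poles bounded by the closure of $D$ form a space of dimension at most $\binom{q+d+1}{d+1}$.
\item[(iii)] If $\F\subset\C(Y)$ is a subfield of transcendence degree $e$ over $\C$, then $\dim(\F\cap P_k)\leq\binom{k+e}{e}$.
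\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in X\setminus0$. The cone over the $Sp(1)$-orbit through $x$ is the image of an equivariant holomorphic map $\iota\colon\C^2\setminus0\to X\setminus0$, where $\C^2$ has weights $(1,1)$. The pull-back of an equivariant bundle by $\iota$ descends to $\PP^1$; we call this its restriction to the twistor line. The curvature of the cone is annihilated by the radial field and has type $(1,1)$ for all the complex structures. So $\iota^*TX$ is flat and has a parallel frame, which is holomorphic and has the same weight as the constant vector fields of $\C^2$. Hence $TX$ restricts to $\OO(1)^{d}$. The normal bundle of $X$ in $\Y$ restricts to $\OO(1)$, so $T\Y$ restricts to $\OO(1)^{d+1}$.

Let $\mathcal E$ be an equivariant bundle on $\Y^\circ$ which restricts to a sum of copies of $\OO(q)$. We claim that a non-zero invariant section of $\mathcal E$ vanishes at $x$ to order at most $q$. Let $j$ be the least integer for which the $j$-jet of the section is not identically zero along $\iota$. This jet is a non-zero section of $\iota^*(\operatorname{Sym}^jT^*\Y\otimes\mathcal E)$, that is, of a sum of copies of $\OO(q-j)$. It vanishes to order at most $q-j$ at any point, and the claim follows.

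For a divisor $D$ on $Y$, let $\mathcal D$ be the closure of $D\times\C^*$ in $\Y^\circ$, and let $\deg D$ be the degree of $\OO(\mathcal D)$ on the twistor lines. It does not depend on $x$, since $X\setminus0$ is connected. If $D$ is prime, the closure of $\mathcal D$ in $\Y$ contains $0$, so it meets $X$ in dimension $d-1>0$. The claim, applied to the canonical section, gives $\deg D\geq1$. Applied to $\Omega^p_{\Y^\circ/\C}(-\mathcal D)$ twisted by the character of weight $k$, it gives (i). Applied to $\OO(\mathcal D)$ it gives (ii).

Finally, functions of weight $k$ are determined by their $k$-jets at $x$, hence by their $k$-jets at a general point of $\Y$. So the elements of $P_k$ are determined by their $k$-jets at a general point of $Y$. Near such a point the elements of $\F\cap P_k$ depend on only $e$ local coordinates. This proves (iii).
\end{proof}

\begin{corollary}\label{hodge}
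The space $H^2(Y_\reg,\C)$ is spanned by classes of divisors.
\end{corollary}
\begin{proof}
By Lemma \ref{twistor}(i), no non-zero regular $2$-form on $Y_\reg$ is logarithmic. Thus the step $F^2$ of the Hodge filtration of $H^2(Y_\reg)$ vanishes. The weights are at least $2$, so this Hodge structure is pure of type $(1,1)$. It is therefore a quotient of the second cohomology of a smooth compactification \cite{deligne}. The latter has $h^{2,0}=0$, and we apply the Lefschetz theorem on $(1,1)$-classes.
\end{proof}

\begin{lemma}\label{period}
There are a deformation $Y$ of $X$ and a homotopy in $\Y^\circ$ from the inclusion $M\subset X$ to a map $i\colon M\to Y_\reg$, such that the coordinates of $i^*[\omega]$ in a basis of $H^2(M,\Q)$ are algebraically independent over $\Q$.
\end{lemma}
\begin{proof}
By Namikawa \cite{namflops}, \cite[Proposition 1.11 and \S5]{nampoisson}, the Poisson deformations of $X$ are unobstructed, and the universal one is realized by an affine family $\mathcal X\to\C^b$ with an action of $\C^*$ of positive weights. Since $X$ is terminal, the first order variation of the class of the symplectic form identifies the tangent space of $\C^b$ at $0$ with $H^2(X_\reg,\C)=H^2(M,\C)$. Over a small ball in $\C^b$, the inclusion of $M$ extends to a smooth family of embeddings into the smooth loci of the fibres. The resulting period map from the ball to $H^2(M,\C)$ is holomorphic and has invertible differential at $0$. So some point $u$ of the ball has a period with algebraically independent coordinates. Let $\Y$ be the pull-back of $\mathcal X$ by the orbit map $s\mapsto s\cdot u$. The embeddings over $s\in[0,1]$ give the homotopy.
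\end{proof}

\section{Torus fibrations of $3$-Sasakian cones}
We begin with an alternative which resembles Khinchin's flatness theorem for convex bodies: a polarization either has many sections or is thin in some direction. The use of Theorem \ref{birkar}(ii) to control a pseudo-effective threshold is borrowed from \cite{birkar3}.

\begin{lemma}\label{flatness}
Given positive integers $e$ and $I$, there is a positive integer $c$ with the following property. Let $(B,\Delta)$ be a projective lc pair of positive dimension at most $e$, with $I(K_B+\Delta)\sim0$. Let $H$ be an effective ample $\Q$-divisor supported in $\lfloor\Delta\rfloor$. Then for every positive integer $j$ one of the following holds:
\begin{enumerate}
\item[(i)] the space $H^0(B,\lfloor cjH\rfloor)$ generates the field $\C(B)$;
\item[(ii)] there are finitely many lc places $w_i$, with $w_i(H)\leq c/j$, such that the ring of functions $g\in\OO(B\setminus\Supp H)$ with $w_i(g)\geq0$ for all $i$ has transcendence degree less than $\dim B$.
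\end{enumerate}
\end{lemma}
\begin{proof}
Let $B_1$ be a $\Q$-factorial dlt modification of $(B,\Delta)$. Let $B_2$ be a $\Q$-factorial model extracting the finitely many divisors whose log discrepancy for $(B_1,0)$ is less than $1/I$. Then $B_2$ is $\frac1I$-lc. The extracted divisors are lc places of $(B,\Delta)$, because the log discrepancies of this pair lie in $\frac1I\mathbb Z$. So the crepant boundary $\Delta_2$ is effective, and the pull-back $H_2$ of $H$ is supported in $\lfloor\Delta_2\rfloor$. Put
\[
\Theta=\tfrac12\big(\lceil4jH_2\rceil-4jH_2\big),\qquad \epsilon=\tfrac1{2I}.
\]
Since $0\leq\Theta\leq\frac12\Delta_2$, the pair $(B_2,\Theta)$ is $\epsilon$-lc. As $H_2$ is semiample, there is an effective $\Gamma\sim_\Q jH_2$ such that $(B_2,\Theta+2\Gamma)$ is still $\epsilon$-lc.

Suppose that $K_{B_2}+\Gamma$ is pseudo-effective. Then the integral divisor
\[
D=2K_{B_2}+\lceil4jH_2\rceil\sim_\Q2(K_{B_2}+\Theta+2\Gamma)
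\]
is big. A minimal model $B_3$ of $(B_2,\Theta+2\Gamma)$ is $\epsilon$-lc, the image of $D$ on it is nef and big, and $-K_{B_3}$ is $\Q$-linearly equivalent to the image of $\Delta_2$. By Theorem \ref{birkar}(iii), $|qD|$ defines a birational map for a multiple $q$ of $I$ depending only on $e$ and $I$. Moreover
\[
qD\sim q\big(\lceil4jH_2\rceil-2\Delta_2\big)\leq4qjH_2 .
\]
So (i) holds if $c\geq4q$.

Otherwise a $(K_{B_2}+\Gamma)$-minimal model program ends with a Mori fibre space $B_3\to B_4$. Let $H_3$ be the image of $H_2$. A general fibre $\Phi$ is an $\epsilon$-lc Fano variety, and $-K_\Phi-jH_3|_\Phi$ is ample. By Theorem \ref{birkar}(ii), the volume and the Cartier index of $-K_\Phi$ are bounded in terms of $e$ and $I$. Intersecting with $(-K_\Phi)^{\dim\Phi-1}$, we see that the same is true of the coefficients of $jH_3|_\Phi$. Let $w_i$ be the valuations of the horizontal components of $H_3$. They are lc places, and $w_i(H)\leq c/j$ for a suitable $c$. A function $g$ as in (ii) has no horizontal poles on $B_3$, so it comes from $B_4$.
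\end{proof}

From now on $Y$ is a deformation of $X$, and $\K=\C(Y)$.

\begin{lemma}\label{complement}
There are an integer $N$, depending only on $n$, and $f\in P_{Nd}\setminus P_{Nd-1}$ such that
\[
a(v):=v(\omega^m)-\tfrac1Nv(f)\geq0
\]
for every valuation $v$ of $\K$.
\end{lemma}
\begin{proof}
The map $X\setminus0\to Z$ is a Seifert bundle, and $K_X$ is the pull-back of $K_Z+\Theta$ for a pair as in Theorem \ref{birkar}(i). That theorem gives a rational $N$-canonical form $\eta$ on $Z$ with divisor $-N\Theta^+$. The variety $X$ is birational to $Z\times\PP^1$, with a homogeneous coordinate $u$ on the second factor. The form $\eta\otimes(\dlog u)^N$ is $\C^*$-invariant, so it equals $(\omega^m)^N/f_0$, where $f_0$ has weight $Nd$. The divisor of $f_0$ is the pull-back of $N(\Theta^+-\Theta)$, whence $f_0\in R_{Nd}$. The same form defines an lc pair on $Z\times\PP^1$. Therefore $(X,\frac1N\dv f_0)$ is lc, also at the vertex.

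Lift $f_0$ to a function $f$ of weight $Nd$ on $\Y$. By inversion of adjunction \cite{kawakita}, $(\Y,X+\frac1N\dv f)$ is lc near $X$, hence everywhere. Passing to the quotient, we find that $(\bar Y,\Delta)$ is lc, where $\Delta$ is the sum of $Z$ and of the closure of $\frac1N\dv(f|_Y)$. By \eqref{infinity}, the divisor of $(\omega^m)^N/f$ on $\bar Y$ is $-N\Delta$. So $a(v)$ is the log discrepancy of $v$ for this pair.
\end{proof}

\begin{proposition}\label{structure}
There is a bounded integer $k$ with the following property. For every deformation $Y$ there are a subfield $\F\subset\K$, algebraically closed in $\K$, an integer $0\leq r\leq m$, and a Galois extension $\tilde\F/\F$ with group $W$ of bounded order, such that:
\begin{enumerate}
\item[(i)] $\F$ is generated by $\F\cap P_k$;
\item[(ii)] the subring $P\cdot\tilde\F$ of the field $\tilde\K=\K\otimes_\F\tilde\F$ is a Laurent polynomial ring $\tilde\F[x_1^{\pm1},\dots,x_r^{\pm1}]$, and $W$ acts faithfully on the lattice $\Lambda$ of its units modulo $\tilde\F^*$;
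\item[(iii)] there are algebraically independent $J_1,\dots,J_r\in\tilde\F$ and a $2$-form $\omega'$ of $\tilde\F$ such that $J=\sum J_i\otimes[x_i]\in\tilde\F\otimes\Lambda$ is $W$-invariant and
\begin{equation}\label{normalform}
\omega=\sum_{i=1}^rdJ_i\wedge\dlog x_i+\omega';
\end{equation}
\item[(iv)] every $W$-invariant polynomial of degree at most $j$ in the $J_i$ belongs to $P_{2j}$.
\end{enumerate}
For the product family, $\F$ can be taken $\C^*$-invariant and the $J_i$ homogeneous of degree two.
\end{proposition}
\begin{proof}
\emph{Step 1: the fibration.} We use the pair $(\bar Y,\Delta)$ of Lemma \ref{complement}. Let $\mathcal V$ be the set of its lc places $v$ such that $v(\omega)\geq0$ and $v(f)\geq0$. Note that $v_Z\notin\mathcal V$. For a finite, possibly empty, subset $\mathcal S\subset\mathcal V$ put
\[
A(\mathcal S)=\{g\in P\mid v(g)\geq0\text{ for all }v\in\mathcal S\}.
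\]
Choose $\mathcal S$ so that the transcendence degree $e$ of $A(\mathcal S)$ is minimal. Since $f\in A(\mathcal S)$, we have $e\geq1$. Put $r=d-e$.

Let $Y_1\to\bar Y$ be a $\Q$-factorial model which extracts exactly the exceptional members of $\mathcal S$. It is a crepant model, with effective boundary, of the klt log Fano pair $(\bar Y,(1-\epsilon)\Delta)$ for small $\epsilon>0$. So it is of Fano type. We have $A(\mathcal S)=\OO(Y_1\setminus Z)$, where $Z$ also denotes the strict transform. A minimal model program for $Z$ gives a $\Q$-factorial variety $Y_2$ of Fano type and a contraction
\[
\varphi\colon Y_2\to B,\qquad \tfrac1\nu Z=\varphi^*H,
\]
with $H$ effective and ample. Here $B\setminus\Supp H=\Spec A(\mathcal S)$ and $H^0(B,\lfloor jH\rfloor)=A(\mathcal S)\cap P_j$. Put $\F=\C(B)$. The image $\Delta_2$ of the crepant boundary defines an lc pair on $Y_2$ with log discrepancies $a(v)$ and with $K_{Y_2}+\Delta_2\sim_\Q0$. Every prime divisor of $Y_2$ is a divisor of $Y$, or $Z$, or a member of $\mathcal S$.

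We claim that every valuation $v$ of $\K$ satisfies
\begin{equation}\label{poles}
v(\omega)\geq-2\,v(\varphi^*H),\qquad v(f)\geq-Nd\,v(\varphi^*H).
\end{equation}
The second inequality holds because $f\in H^0(B,\lfloor NdH\rfloor)$. For the first, write locally $q\varphi^*H=\dv z$, and normalize in $\K(z^{1/q})$. In codimension one this covering ramifies only along $Z\subset\lfloor\Delta_2\rfloor$, so the reduced preimage of $\lfloor\Delta_2\rfloor$ defines an lc pair on it. By \eqref{infinity} and the definition of $\mathcal V$, Theorem \ref{extension} applies to $z^{2/q}\omega$. This proves the claim.

\emph{Step 2: the fibres are tori.} We may assume $r>0$ in this step. Let $G$ be the fibre of $\varphi$ over a general point $b$. It is of Fano type. The divisor $Z$ and the zeros of $f\in\F$ are vertical, so the horizontal components of $\Delta_2$ belong to $\mathcal S$. Hence $\Delta_G=\Delta_2|_G$ is reduced, and $K_G+\Delta_G\sim_\Q0$.

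By \eqref{poles}, on a log resolution of $(Y_2,\Delta_2)$ the form $\omega$ has logarithmic poles near the fibre over $b$. So $\omega|_G$ is logarithmic. Its class vanishes on a dense open set by Corollary \ref{hodge}, and therefore $\omega|_G=0$. Contract $\omega$ with local logarithmic lifts of a vector $\partial\in T_bB$ and restrict to the fibre. The result does not depend on the lifts, and it is a logarithmic, hence closed, $1$-form $\alpha_\partial$ on $G$. Let $G^\circ$ be the locus where $(G,\Delta_G)$ is log smooth. Its complement has codimension at least two, and the $\alpha_\partial$ are sections of $\Omega^1_{G^\circ}(\log\Delta_G)$.

Since $\omega$ is non-degenerate, there are $r$ of these forms with $\alpha_1\wedge\dots\wedge\alpha_r\neq0$. This product is a section of $K_G+\Delta_G$, so it has no zeros. Thus the $\alpha_i$ are a frame of $\Omega^1_{G^\circ}(\log\Delta_G)$ and a basis of its space of sections. The dual vector fields commute, and they span the Lie algebra of the connected automorphism group $T$ of $(G,\Delta_G)$. So $T$ is commutative and has an open orbit, which we identify with $T$, such that
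\[
G^\circ\setminus\Delta_G\subset T\subset G\setminus\Delta_G .
\]
The group $T$ is linear, since $G$ is rationally connected. It has no additive factor, since its invariant forms, which are spanned by the $\alpha_i$, are logarithmic. Hence $T$ is a torus, and the $\alpha_\partial$ are exactly the linear combinations of the forms $\dlog\chi$, where $\chi$ is a character.

Let $Y_b$ be the fibre of $Y\to\Spec A(\mathcal S)$ over $b$. It is smooth, irreducible, affine and birational to $T$. The elements of $P$ are regular on $G\setminus\Delta_G$, so $\OO(Y_b)\subset\OO(T)$. On the other hand the forms $\alpha_\partial$ are regular on $Y_b$, so the characters have neither zeros nor poles there. We conclude that $Y_b=T$.

\emph{Step 3: the form \eqref{normalform}.} The geometric generic fibre is isomorphic to a very general fibre, after an identification of the ground fields. So Step 2 applies to it. Let $\Lambda$ be its lattice of units modulo constants, let $W$ be the image of the absolute Galois group of $\F$ in $\operatorname{Aut}\Lambda$, and let $\tilde\F$ be the corresponding extension. By Hilbert's Theorem 90, each element of $\Lambda$ is represented by a unit defined over $\tilde\F$. This gives (ii). The fibres are isotropic, so $r\leq m$. By Minkowski's bound for finite subgroups of $GL_r(\mathbb Z)$, we have $|W|\leq\gamma$ for some $\gamma=\gamma(n)$.

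By Step 2, $\omega=\sum\beta_i\wedge\dlog x_i+\omega'$, where the $\beta_i$ are $1$-forms of $\tilde\F$, and $\omega'$ is a Laurent polynomial whose coefficients are $2$-forms of $\tilde\F$. The equation $d\omega=0$ gives $x_i\,\partial\omega'/\partial x_i=-d\beta_i$. The left side has no constant term, so both sides vanish.

Let $U$ be a small smooth affine model of $\tilde\F$, such that $U\times(\C^*)^r$ maps to $Y_\reg$. Every line bundle on this product comes from $U$. By Corollary \ref{hodge}, so does the class of $\omega$. Hence the classes $[\beta_i]\in H^1(U,\C)$ vanish, and $\beta_i=dJ_i$ with $J_i\in\OO(U)$, by the algebraic de Rham theorem. The $J_i$ are algebraically independent because $\omega$ is non-degenerate. The element $\sum\beta_i\otimes[x_i]$ does not depend on the choice of the $x_i$, so it is $W$-invariant. After averaging $J$ over $W$ we obtain (iii).

For a valuation $w$ of $\tilde\F$, formulas \eqref{normalform} and \eqref{poles} give $w(dJ_i)\geq\hat w(\omega)\geq-2w(H)$. By (V1), $w(J_i)\geq-2w(H)$. This proves (iv).

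\emph{Step 4: the bound.} Write $\omega^m=\sigma\wedge\dlog x_1\wedge\dots\wedge\dlog x_r$, where $\sigma$ is an $e$-form of $\tilde\F$. The group $W$ acts on $\sigma$ by signs. So $\sigma^{2N}/f^2$ is a rational $2N$-canonical form on $B$. Denote its divisor by $-2N\Delta_B$, and let $a_B$ be the log discrepancy for $(B,\Delta_B)$. By (V1) and (V2),
\[
a(v)\geq a_B(v|_\F),\qquad a(\hat w)=a_B(w).
\]
Here $v$ is a valuation of $\K$ which is non-trivial on $\F$, and $\hat w$ is the Gauss extension of any extension of $w$ from $\F$ to $\tilde\F$. The second relation shows that $a_B\geq0$. Each prime divisor of $B$ is dominated by a prime divisor of $Y_2$, on which $a\leq1$. So the first relation shows that $\Delta_B$ is effective. Applied to $v_Z$, it shows that $\Supp H\subset\lfloor\Delta_B\rfloor$.

Let $c$ be the constant of Lemma \ref{flatness} for dimension at most $d$ and $I=2N$. We apply the lemma with $j=Nd\gamma c+1$. Suppose that its alternative (ii) holds, and let $v_i$ be the normalized valuation of $\K$ proportional to $\hat w_i|_\K$. Then $v_i$ is an lc place, and $v_i|_\F=\rho_iw_i$ with $1\leq\rho_i\leq\gamma$. Hence $v_i(\varphi^*H)\leq\gamma c/j<1/(Nd)$. By \eqref{poles}, the integers $v_i(\omega)$ and $v_i(f)$ are greater than $-1$, so $v_i\in\mathcal V$. But adding the $v_i$ to $\mathcal S$ lowers the transcendence degree of $A(\mathcal S)$, contrary to our choice. So alternative (i) holds, and we take $k=cj$.

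\emph{Step 5: homogeneity.} For the product family take $f=f_0$. The connected group $\C^*$ preserves $(\bar Y,\Delta)$, so it fixes each lc place, and $\F$ is invariant. The Euler vector field $\xi$ extends to $\tilde\K$ and preserves $\tilde\F$ and $P\cdot\tilde\F$. Thus $\xi(x_i)/x_i$ is a Laurent polynomial. In the equation $\mathcal L_\xi\omega=2\omega$, take the constant term with respect to the variables $x_1,\dots,x_r$, and then the coefficient of $\dlog x_i$. This gives $d(\xi J_i)=2dJ_i$. So $\xi J-2J$ is a $W$-invariant constant, which we absorb into $J$.
\end{proof}

Let $T$ be the torus with character lattice $\Lambda$, so that $\ft^*=\Lambda\otimes\C$. By (iii) and (iv), $J$ induces a dominant morphism
\[
\mu\colon Y\to\ft^*/W.
\]
Let $\ft^*_\circ$ be the open set where $W$ acts freely.

\begin{lemma}\label{action}
The variety $Y\times_{\ft^*/W}\ft^*_\circ$ is irreducible, with function field $\tilde\K$. It carries an effective algebraic action of $T$, which preserves $\omega$ and has moment map $J$.
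\end{lemma}
\begin{proof}
Since $W$ acts faithfully on $\C(J)$, we have $\tilde\F=\F\otimes_{\C(J)^W}\C(J)$, whence the first assertion. Let $\delta\neq0$ be an invariant polynomial vanishing outside $\ft^*_\circ$. The ring $P[1/\delta][J_1,\dots,J_r]$ is \'etale over $P[1/\delta]$, so it is closed under the Poisson bracket. It is thus a subring of $\tilde\F[x_1^{\pm1},\dots,x_r^{\pm1}]$ stable under the derivations $\{J_i,\cdot\}=\pm x_i\,\partial/\partial x_i$. Hence it is graded by $\Lambda$. The spectra of these rings cover our variety, and the resulting actions agree. The last assertion is \eqref{normalform}, with the appropriate sign convention for moment maps.
\end{proof}

Taking $Y=X$ in Proposition \ref{structure} and Lemma \ref{action}, we obtain our first main result.

\begin{theorem}\label{jordan}
For every $n\geq1$ there is an integer $k(n)$ with the following property. Let $X$ be the cone over a compact $3$-Sasakian manifold of dimension $4n+3$. Then there are a complex torus $T\cong(\C^*)^r$, with $0\leq r\leq n+1$, a finite group $W\subset\operatorname{Aut}T$, and a dominant morphism $\mu\colon X\to\ft^*/W$, homogeneous of degree two, such that:
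\begin{enumerate}
\item[(i)] on the covering $X\times_{\ft^*/W}\ft^*_\circ$ of $\mu^{-1}(\ft^*_\circ/W)$, the projection to $\ft^*$ is the moment map of an effective algebraic action of $T$;
\item[(ii)] the general orbits project isomorphically onto isotropic subvarieties of $X$, and these are the general fibres of a map whose components are homogeneous holomorphic functions of degree at most $k(n)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{volume}
If $\vol(M)<k(n)^{-2n-2}\vol(S^{4n+3})$, then the torus $T$ is non-trivial.
\end{corollary}
\begin{proof}
If $r=0$, there are $d$ algebraically independent functions of degree at most $k=k(n)$. So $\dim(R_0\oplus\dots\oplus R_j)\geq\binom{\lfloor j/k\rfloor+d}{d}$. The left side is asymptotic to $\frac{\vol(M)}{\vol(S^{4n+3})}\frac{j^d}{d!}$ (cf. \cite{msy}).
\end{proof}

\section{Transverse geometry of the torus fibration}
We keep the notation of Proposition \ref{structure}, for an arbitrary deformation $Y$. The field $\F$ has transcendence degree $e=d-r\geq n+1$. For $S\in\ft$ we write $J_S=\langle J,S\rangle$. By \eqref{normalform}, $\F$ is closed under the Poisson bracket. At a general point of a model of $\F$, the Hamiltonian vector fields span the tangent space to the fibre of $\mu$.

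We first show that $\mu$ contracts no divisor. Let $\PP$ be the projective closure of $\ft^*$.

\begin{lemma}\label{moment}
Assume $r>0$.
\begin{enumerate}
\item[(i)] If $v$ extends $v_Z$ to $\tilde\K$, then $v(J_S)=-2/\nu$ for every $S\neq0$. The divisor $Z$ dominates the divisor at infinity of $\PP/W$.
\item[(ii)] The image in $\ft^*/W$ of a prime divisor $E\subset Y$ has codimension at most one. If $E$ dominates a prime divisor which meets $\ft^*_\circ/W$, then the pull-back of that divisor has multiplicity one along $E$.
\end{enumerate}
\end{lemma}
\begin{proof}
In this proof $J_1,\dots,J_r$ are the components of $J$ in an arbitrary complex basis. Let $\theta_1,\dots,\theta_r$ be the dual linear combinations of the forms $\dlog x_i$, and put
\[
\Xi=dJ_1\wedge\theta_1\wedge\dots\wedge dJ_r\wedge\theta_r .
\]
The $J_i$ Poisson commute with $\tilde\F$, and $\Pi(dJ_i,\theta_j)=\pm\delta_{ij}$. So $\langle\Pi^r,\Xi\rangle$ is a non-zero constant, and
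\begin{equation}\label{pairing}
v(\Xi)\leq-v(\Pi^r)
\end{equation}
for every valuation $v$. Also $v(\theta_i)\geq0$. Both facts remain true if we add to the $\theta_i$ linear combinations of forms $\dlog g$ with $g\in\tilde\F^*$.

Let $v$ extend $v_Z$. Each $J_i$ is a root of $\prod_{g\in W}(t-gJ_i)$, so Proposition \ref{structure}(iv) gives $v(J_i)\geq-2/\nu$. By \eqref{infinity} and \eqref{pairing}, all these inequalities are equalities, and $v(dJ_1\wedge\dots\wedge dJ_r)=-2r/\nu$. Thus $\dlog J_1\wedge d(J_2/J_1)\wedge\dots\wedge d(J_r/J_1)$ has order zero. So the residues of $J_2/J_1,\dots,J_r/J_1$ are algebraically independent. This proves (i).

Now let $v$ extend the normalized valuation of $E$. By (V3) and \eqref{pairing}, $v(\Xi)\leq1$. Let $g\in W$ generate the inertia group of $v$. It acts trivially on the residue field, and non-zero $g$-invariant functions and forms have integer order. Choose the basis so that $gJ_i=\zeta_iJ_i$, with $\zeta_i\neq1$ exactly for $i\leq p$. By averaging over the powers of $g$, we can modify the $\theta_i$ as allowed above so that $g\theta_i=\zeta_i^{-1}\theta_i$.

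All the $J_i$ are integral over $P$, so $v(J_i)\geq0$, and the inequality is strict for $i\leq p$. For such $i$ the invariant form $dJ_i\wedge\theta_i$ has therefore order at least $1$. The centre of $v$ in $\ft^*$ lies in the fixed subspace of $g$; let $q$ be its codimension there. At a general point of the centre, choose local coordinates on this subspace which are polynomials in $J_{p+1},\dots,J_r$, and whose first $q$ members $y_1,\dots,y_q$ define the centre. The numbers $v(y_i)$ are positive integers, and $v(dJ_{p+1}\wedge\dots\wedge dJ_r)\geq\sum_{i\leq q}v(y_i)$. Hence
\[
p+\sum_{i\leq q}v(y_i)\leq v(\Xi)\leq1 .
\]
So $p+q\leq1$. If the centre is a divisor meeting $\ft^*_\circ$, then $p=0$, $q=1$ and $v(y_1)=1$.
\end{proof}

Put $A=\F\cap P$ and $A_j=\F\cap P_j$. We may assume $k\geq2|W|$, so that $A_k$ contains generators of $\C[\ft^*]^W$. The space $V=A_{2k}$ contains the brackets of elements of $A_k$. Let
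\[
\pi\colon Y\to B_0\subset V^*
\]
be the evaluation map, where $B_0$ is the closure of the image. The function field of $B_0$ is $\F$, and $\mu$ factors through $B_0$. By Lemma \ref{twistor}(iii), $\dim V$ is bounded and $B_0$ has degree at most $(2k)^e$. So there is a polynomial $h$ of bounded degree, not identically zero on $B_0$, such that
\[
B_h=B_0\cap\{h\neq0\}
\]
is smooth and maps to $\ft^*_\circ/W$.

We call a prime divisor $E\subset Y$ \emph{contracted} if $\dim\pi(E)\leq e-2$. If $g_1,\dots,g_e\in V$ are algebraically independent, the form $dg_1\wedge\dots\wedge dg_e$ vanishes along every contracted divisor. By Lemma \ref{twistor}(i), \emph{the sum of the contracted divisors has bounded degree}. In particular their number is bounded.

A subfield of $\C$ will be called \emph{small} if it is algebraically closed and has bounded transcendence degree over $\Q$. Subvarieties of bounded total degree in a space of bounded dimension are defined over a small field, as one sees from their Chow coordinates.

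\begin{proposition}\label{base}
There is a dense affine open set $B^\circ\subset B_h$, with preimage $Y^\circ\subset Y$, such that:
\begin{enumerate}
\item[(i)] $\OO(Y^\circ)\cap\F=\OO(B^\circ)$;
\item[(ii)] $Y\setminus Y^\circ$ contains a bounded number of prime divisors;
\item[(iii)] $B^\circ$ and the map $B^\circ\to\ft^*/W$ are defined over a small field.
\end{enumerate}
\end{proposition}
\begin{proof}
Call a prime divisor of $B_h$ \emph{polar} if some element of $A$ has a pole along it. No divisor of $Y$ dominates a polar divisor, so there are finitely many of them. Let $B^\circ$ be their complement. Then $A\subset\OO(B^\circ)$, and (i) follows by localization. A prime divisor in $Y\setminus Y^\circ$ is either contracted or a component of $\{h=0\}$. So (ii) follows from Lemma \ref{twistor}(i).

Fix a basis of $V$ containing a basis $\{g_i\}$ of $A_k$. Let $\kappa$ be a small field over which $B_0$, $h$, the map to $\ft^*/W$ and the brackets $\{g_i,g_j\}$ are defined. Then the rational vector fields $\zeta_i=\{g_i,\cdot\}$ on $B_0$ are defined over $\kappa$. It remains to treat the polar divisors $D$ which are not defined over $\kappa$. Such a divisor meets every dense open set defined over $\kappa$. In particular the $\zeta_i$ are regular at its generic point. There are two cases.

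\emph{Case 1: some $\zeta_i$ is not tangent to $D$.} Let $g\in A_q$ have a pole along $D$. Each application of $\zeta_i$ raises the order of the pole by one, and $\zeta_i^{\,j}(g)\in A_{q+jk}$. Hence, for $l$ sufficiently divisible, $A_l$ contains a function with a pole of order at least $l/2k$ along $D$. Fix a multiple $l$ of $2k$ which works for all the divisors $D$ in this case.

Take a smooth projective model of $\F$ on which $V$ and $A_l$ define morphisms. Let $2kH_1$ and $lH_2$ be the polar divisors of general members of these two spaces. Then $H_1$ and $H_2$ are nef, $H_2\geq H_1$, and $2kH_2\geq\sum D$. Moreover $H_2^e\leq1$ by Lemma \ref{twistor}(iii), since $A_l$ defines a birational map. The total degree of the divisors $D$, as subvarieties of $V^*$, is therefore
\[
(2k)^{e-1}\sum D\cdot H_1^{e-1}\leq(2k)^e\,H_2\cdot H_1^{e-1}\leq(2k)^e\,H_2^e\leq(2k)^e .
\]
So they are all defined over one small field.

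\emph{Case 2: all the $\zeta_i$ are tangent to $D$.} Then $r>0$. Let $C$ be the normalization of $\PP/W$ in the algebraic closure of its function field in $\F$. It is defined over $\kappa$. There is a dense open set $U\subset B_h$, defined over $\kappa$, such that $U\to C$ is a smooth morphism with irreducible fibres, whose tangent spaces are spanned by the $\zeta_i$. So $D\cap U$ is the preimage of a prime divisor $D_C\subset C$. The latter is not defined over $\kappa$, and therefore its image in $\PP/W$ meets $\ft^*_\circ/W$.

By Lemma \ref{moment}, every prime divisor $E$ of $\bar Y$ dominates either $C$ or a prime divisor of $C$. Suppose that $E$ dominates $D_C$. Then $E\neq Z$, and the pull-back of $D_C$ has multiplicity one along $E$. We claim that $E$ is contracted. Otherwise it dominates a prime divisor $D'$ of the normalization of $B_0$. As $D'$ dominates $D_C$, it is not defined over $\kappa$, so it meets $U$ and coincides with $D$. This is impossible, because $D$ is polar.

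Let $D_*$ be the sum of all the divisors $D_C$. We have shown that a function in $H^0(C,D_*)$ has on $\bar Y$ at most simple poles, all along contracted divisors. By Lemma \ref{twistor}(ii), $\dim|D_*|$ is bounded. Now $C$ is rationally connected, being dominated by $\bar Y$. So a resolution of $C$ has discrete Picard scheme, and $D_*$ is linearly equivalent to a divisor defined over $\kappa$. Thus $D_*$ is a point of a projective space of bounded dimension defined over $\kappa$. It is then defined over a small field containing $\kappa$, and so are the divisors $D$.
\end{proof}

Put $\tilde B^\circ=B^\circ\times_{\ft^*/W}\ft^*$. It is a smooth irreducible affine variety with function field $\tilde\F$. Let $\tilde B$ be obtained from it by removing the finitely many points which lie over the images of the singular points of $Y$. Finally, put $\tilde Y=Y^\circ\times_{B^\circ}\tilde B$. By Lemma \ref{action}, $T$ acts on the smooth variety $\tilde Y$. By Proposition \ref{base}(i) and Galois descent,
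\[
\tilde\pi\colon\tilde Y\to\tilde B
\]
is its quotient in the sense of geometric invariant theory. We now describe this quotient. Part (iii) below is a version of the Duistermaat--Heckman formula \cite{dh}.

\begin{proposition}\label{walls}
There are finitely many prime divisors $\Sigma_a\subset\tilde B$, called walls, primitive cocharacters $S_a$ of $T$, and complex numbers $c_a$ with the following properties.
\begin{enumerate}
\item[(i)] On $\Sigma_a$ one has $J_{S_a}=c_a$.
\item[(ii)] If two distinct walls $\Sigma_a$ and $\Sigma_b$ meet, then $S_a$ and $S_b$ are part of a basis of the lattice of cocharacters.
\item[(iii)] There are prime divisors $D_a\subset\tilde\pi^{-1}(\Sigma_a)$, an element $\tau\in\ft^*$, and a complex linear combination $\beta$ of classes of divisors of $\tilde B$, such that
\begin{equation}\label{dhformula}
[\omega]=\sum_a\big(\lambda c_a+\langle\tau,S_a\rangle\big)[D_a]+\tilde\pi^*\beta
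\end{equation}
in $H^2(\tilde Y,\C)$. Here $\lambda$ is a universal constant.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $y\in\tilde Y$ have a closed orbit. Its stabilizer $T_y$ acts faithfully and symplectically on the tangent space at $y$, and trivially on the tangent space to the orbit. So the slice representation is the sum of a trivial representation and of a space $\C^{2j}$, with coordinates $z_i,u_i$ of non-trivial characters $\chi_i,-\chi_i$. The $\chi_i$ generate the character group of $T_y$. By Luna's slice theorem \cite{luna} and the smoothness of $\tilde B$, the quotient $\C^{2j}/\!/T_y$ is smooth.

Let $\rho$ be the rank of the group of relations among the $\chi_i$. The quotient has dimension $j+\rho$. The minimal monomial generators of its coordinate ring include the $j$ products $z_iu_i$. The other ones come in pairs, exchanged by $z\leftrightarrow u$, and the corresponding relations generate the group of relations. So there are at least $j+2\rho$ minimal generators, and smoothness forces $\rho=0$. Hence $(\chi_1,\dots,\chi_j)$ identifies $T_y$ with $(\C^*)^j$. \'Etale locally on $\tilde B$, the map $\tilde\pi$ is the product of an identity map and of
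\begin{equation}\label{localmodel}
T\times_{T_y}\C^{2j}\to\C^j,\qquad[t,z,u]\mapsto(z_1u_1,\dots,z_ju_j).
\end{equation}

Define the walls as the components of the locus over which the action is not free. Over a general point of $\Sigma_a$, the stabilizer of the closed orbit is a one-dimensional subtorus. Let $S_a$ be a generator of its cocharacter lattice. The differential of $J_{S_a}$ vanishes at the fixed points of this subtorus, which gives (i). In the model \eqref{localmodel}, the branches of the walls are the coordinate hyperplanes, and their cocharacters form a basis for the subtorus $T_y$. This gives (ii).

The model also shows that $\tilde\pi$ is flat, and that $\tilde\pi^*\Sigma_a$ is the sum of two prime divisors. At a general fixed point of $S_a$ over $\Sigma_a$, their normal bundles have weights $1$ and $-1$. Let $D_a$ be the first one. Any other prime divisor of $\tilde B$ has a prime pull-back. The generic fibre of $\tilde\pi$ has trivial Picard group. So Corollary \ref{hodge} gives $[\omega]=\sum b_a[D_a]+\tilde\pi^*\beta$, with $b_a\in\C$ and $\beta$ as in the statement.

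All the classes in this equation have natural lifts to $H^2_T(\tilde Y,\C)$, that of $[\omega]$ being given by the moment map. The kernel of $H^2_T(\tilde Y,\C)\to H^2(\tilde Y,\C)$ is the image of $H^2(BT,\C)=\ft^*$. Hence
\[
[\omega]_T+\tau=\sum b_a[D_a]_T+\tilde\pi^*\beta
\]
for some $\tau\in\ft^*$. Restrict this equation to the subgroup $S_a$ and to one of its fixed points over a general point of $\Sigma_a$. We get $\lambda c_a+\langle\tau,S_a\rangle=b_a$, where $\lambda$ depends only on the normalization of the Cartan model.
\end{proof}

\section{$3$-Sasakian manifolds of dimension greater than seven}
In this section $Y$ is the deformation of Lemma \ref{period}, and $i\colon M\to Y_\reg$ is the map given there. We first show that all the walls with a given cocharacter contribute to a subspace of $H^2(M)$ of bounded dimension.

\begin{lemma}\label{parallel}
For every primitive cocharacter $S$ there is a subspace $U_S=U_{-S}$ of $H^2(M,\Q)$, of dimension at most $2|W|$, with the following property. If $S_a=\pm S$, and $E_a\subset Y$ is the closure of the image of $D_a$, then $i^*[E_a]\in U_S$.
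\end{lemma}
\begin{proof}
For $c\in\C$, the function
\[
Q_{S,c}=\prod_{g\in W}(gJ_S-c)
\]
belongs to $P_{2|W|}$ by Proposition \ref{structure}(iv). Its leading term $Q_S\in R_{2|W|}$ does not depend on $c$, and it is non-zero by Lemma \ref{moment}(i). By Lemma \ref{twistor}(i), applied to the product family, the hypersurface $\{Q_S=0\}\subset X$ has at most $2|W|$ components. Let $U_S$ be the span of their classes in $H^2(X\setminus0,\Q)=H^2(M,\Q)$. Since $Q_{-S}=\pm Q_S$, we have $U_{-S}=U_S$.

The function $Q_{S_a,c_a}$ vanishes on $E_a$. So the closure of $E_a\times\C^*$ in $\Y^\circ$ restricts on $X\setminus0$ to a divisor supported in $\{Q_S=0\}$. The assertion follows, because $i$ is homotopic in $\Y^\circ$ to the inclusion $M\subset X\setminus0$.
\end{proof}

\begin{lemma}\label{meet}
Let $\kappa\subset\C$ be an algebraically closed field over which $\tilde B^\circ$ and $J$ are defined. Suppose that $S_a\neq\pm S_b$, and that $c_a$ and $c_b$ are algebraically independent over $\kappa$. If $n\geq2$, then the walls $\Sigma_a$ and $\Sigma_b$ meet.
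\end{lemma}
\begin{proof}
Let $C_a$ be the normalization of the affine line in the algebraic closure of $\C(J_{S_a})$ in $\tilde\F$. Then $J_{S_a}$ factors through a morphism $\psi_a\colon\tilde B^\circ\to C_a$, defined over $\kappa$. Its fibres over the points not defined over $\kappa$ are irreducible. Since $c_a\notin\kappa$, the closure of $\Sigma_a$ in $\tilde B^\circ$ is such a fibre, say $\psi_a^{-1}(p_a)$. Define $C_b$, $\psi_b$ and $p_b$ in the same way.

The functions $J_{S_a}$ and $J_{S_b}$ are algebraically independent, so $(\psi_a,\psi_b)$ is dominant. Its image contains a dense open subset of $C_a\times C_b$ defined over $\kappa$. By hypothesis $(p_a,p_b)$ belongs to every such subset. Hence the closures of the two walls meet in the smooth variety $\tilde B^\circ$. Their intersection has dimension at least
\[
e-2\geq n-1\geq1 .
\]
It is therefore not contained in the finite set $\tilde B^\circ\setminus\tilde B$.
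\end{proof}

\begin{theorem}\label{main}
For every $n\geq2$ there is a constant $b(n)$ such that every compact connected $3$-Sasakian manifold $M$ of dimension $4n+3$ satisfies $b_2(M)\leq b(n)$.
\end{theorem}
\begin{proof}
The variety $\tilde B$ is open in $B_h\times_{\ft^*/W}\ft^*$. The latter is smooth and is defined by equations of bounded degree in an affine space of bounded dimension, so it has bounded Betti numbers \cite{milnor}. Divisors of $\tilde B$ extend to it. Hence the class $\beta$ in \eqref{dhformula} is a combination of a bounded number of classes of divisors.

The variety $\tilde Y$ is an \'etale $W$-covering of an open set $Y'\subset Y_\reg$. The divisors in $Y^\circ\setminus Y'$ are contracted. So, by Proposition \ref{base}(ii), $Y\setminus Y'$ contains a bounded number of prime divisors. Their classes span the kernel of $H^2(Y_\reg,\C)\to H^2(Y',\C)$. Push \eqref{dhformula} forward to $Y'$, take closures of the divisors, and pull back by $i$. We obtain
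\begin{equation}\label{periodformula}
i^*[\omega]=\sum_aq_a\big(\lambda c_a+\langle\tau,S_a\rangle\big)\,i^*[E_a]+\sum_{j=1}^l\beta_j\gamma_j ,
\end{equation}
where $q_a\in\Q$, $\beta_j\in\C$, $\gamma_j\in H^2(M,\Q)$, and $l$ is bounded.

By Proposition \ref{base}(iii), there is a small field $\kappa_0$ over which $\tilde B^\circ$ and $J$ are defined, and which contains $\lambda$, the $\beta_j$ and the coordinates of $\tau$ in a basis of $\Lambda$. Choose a maximal set of walls $\Sigma_{a_1},\dots,\Sigma_{a_p}$ whose cocharacters are pairwise non-proportional and whose constants $c_{a_1},\dots,c_{a_p}$ are algebraically independent over $\kappa_0$. By Lemma \ref{meet}, any two of them meet. By Proposition \ref{walls}(ii), their cocharacters are distinct modulo $2$. They are also non-zero modulo $2$, being primitive. Therefore
\[
p<2^r\leq2^{n+1}.
\]

Let $\kappa_1$ be the algebraic closure of $\kappa_0(c_{a_1},\dots,c_{a_p})$. By maximality, every wall $\Sigma_a$ satisfies either $c_a\in\kappa_1$, or $S_a=\pm S_{a_j}$ for some $j$. So \eqref{periodformula} and Lemma \ref{parallel} give
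\[
i^*[\omega]\in H^2(M,\kappa_1)+\big(U_{S_{a_1}}+\dots+U_{S_{a_p}}\big)\otimes\C .
\]
The coordinates of $i^*[\omega]$ are algebraically independent over $\Q$. Hence
\[
b_2(M)\leq\operatorname{trdeg}_\Q\kappa_0+p+2p\,|W|,
\]
and the right side is bounded.
\end{proof}

\begin{remark}
The hypothesis $n\geq2$ was used only in Lemma \ref{meet}. For $n=1$ and $r=2$, the closures of two walls meet in a finite set, which may lie under the singular points of $Y$. This is what allows the examples of \cite{bgmr}, and they show that the hypothesis cannot be dropped.
\end{remark}

Theorem \ref{main} has several consequences. The leaf spaces of the one-dimensional and of the three-dimensional Reeb foliation of $M$ have second Betti numbers $b_2(M)+1$ and $b_2(M)$, by the Gysin sequences. So these numbers are bounded for $n\geq2$. Since $\pi_1(M)$ is finite, the theorem also applies to the universal covering of $M$, and it bounds the rank of $\pi_2(M)$.

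Next we consider singularities. Building on his joint work with Namikawa and on \cite{xzkaledin}, Odaka shows in the preprint \cite[Corollary 1.3]{odaka} that every symplectic singularity is analytically isomorphic to the vertex of a conical symplectic variety whose smooth locus is a hyper-K\"ahler cone. The following corollary is the only place where we use this result.

\begin{corollary}\label{singularities}
The link of an isolated symplectic singularity of complex dimension $2n+2\geq6$ has second Betti number at most $b(n)$. The same bound holds for the rank of the divisor class group of its analytic local ring.
\end{corollary}
\begin{proof}
The cone provided by \cite{odaka} is smooth outside the vertex, so the link is a compact $3$-Sasakian manifold. The singularity is rational of dimension at least three, so its local class group embeds in the second integral cohomology of the link.
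\end{proof}

Finally, we return to $3$-quasi-Sasakian manifolds. Put $b(0)=0$.

\begin{corollary}\label{quasi}
Let $M$ be a compact simply connected $3$-quasi-Sasakian manifold of rank $4l+3\neq7$, and let $M''$ be a leaf of its hyper-K\"ahler foliation. Then
\[
b_2(M'')\leq b_2(M)\leq b_2(M'')+b(l).
\]
No such upper bound holds in rank $7$.
\end{corollary}
\begin{proof}
By the local splitting of \cite{cdd} and the de Rham theorem, $M$ is the product of $M''$ and of a compact simply connected manifold of dimension $4l+3$ which is $3$-Sasakian up to scale. For $l=0$ this factor is the three-sphere, and for $l\geq2$ we apply Theorem \ref{main}. The last assertion follows from \cite{bgmr}.
\end{proof}

\begin{remark}
The second Betti number of the hyper-K\"ahler factor is a separate problem, for which we refer to \cite{fwz}. Our constants $k(n)$ and $b(n)$ depend on those of Theorem \ref{birkar}, and we do not obtain explicit values. The method gives no bound for the higher even Betti numbers.
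\end{remark}

\begin{thebibliography}{99}
\bibitem{beauville} A. Beauville, \emph{Symplectic singularities}, Invent. Math. \textbf{139} (2000), 541--549.
\bibitem{bielawski} R. Bielawski, \emph{Complete hyper-K\"ahler $4n$-manifolds with a local tri-Hamiltonian $\mathbb R^n$-action}, Math. Ann. \textbf{314} (1999), 505--528.
\bibitem{birkar1} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. \textbf{190} (2019), 345--463.
\bibitem{birkar2} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. \textbf{193} (2021), 347--405.
\bibitem{birkar3} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES \textbf{137} (2023), 47--105.
\bibitem{bchm} C. Birkar, P. Cascini, C. D. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.
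\bibitem{bg} C. P. Boyer, K. Galicki, \emph{Sasakian geometry}, Oxford University Press, 2008.
\bibitem{bgm} C. P. Boyer, K. Galicki, B. M. Mann, \emph{A note on smooth toral reductions of spheres}, Manuscripta Math. \textbf{95} (1998), 149--158.
\bibitem{bgmr} C. P. Boyer, K. Galicki, B. M. Mann, E. G. Rees, \emph{Compact $3$-Sasakian $7$-manifolds with arbitrary second Betti number}, Invent. Math. \textbf{131} (1998), 321--344.
\bibitem{bfn} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. \textbf{22} (2018), 1071--1147.
\bibitem{cdd} B. Cappelletti Montano, A. De Nicola, G. Dileo, \emph{The geometry of $3$-quasi-Sasakian manifolds}, Internat. J. Math. \textbf{20} (2009), 1081--1105.
\bibitem{deligne} P. Deligne, \emph{Th\'eorie de Hodge, II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.
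\bibitem{dh} J. J. Duistermaat, G. J. Heckman, \emph{On the variation in the cohomology of the symplectic form of the reduced phase space}, Invent. Math. \textbf{69} (1982), 259--268.
\bibitem{fwz} J. Fu, S. Wang, Z. Zheng, \emph{A linear bound for the second Betti number of hyperk\"ahler manifolds}, arXiv:2611.39840.
\bibitem{gs} K. Galicki, S. Salamon, \emph{Betti numbers of $3$-Sasakian manifolds}, Geom. Dedicata \textbf{63} (1996), 45--68.
\bibitem{gkkp} D. Greb, S. Kebekus, S. J. Kov\'acs, T. Peternell, \emph{Differential forms on log canonical spaces}, Publ. Math. IH\'ES \textbf{114} (2011), 87--169.
\bibitem{hlw} Z. Hu, K. Liu, X. Wan, \emph{Transverse rational curves and the LeBrun--Salamon conjecture}, arXiv:2610.10410.
\bibitem{kawakita} M. Kawakita, \emph{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.
\bibitem{kollar} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.
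\bibitem{ls} C. LeBrun, S. Salamon, \emph{Strong rigidity of positive quaternion-K\"ahler manifolds}, Invent. Math. \textbf{118} (1994), 109--132.
\bibitem{luna} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973), 81--105.
\bibitem{msy} D. Martelli, J. Sparks, S.-T. Yau, \emph{Sasaki--Einstein manifolds and volume minimisation}, Comm. Math. Phys. \textbf{280} (2008), 611--673.
\bibitem{milnor} J. Milnor, \emph{On the Betti numbers of real varieties}, Proc. Amer. Math. Soc. \textbf{15} (1964), 275--280.
\bibitem{namflops} Y. Namikawa, \emph{Flops and Poisson deformations of symplectic varieties}, Publ. Res. Inst. Math. Sci. \textbf{44} (2008), 259--314.
\bibitem{nampoisson} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. \textbf{156} (2011), 51--85.
\bibitem{namfinite} Y. Namikawa, \emph{A finiteness theorem on symplectic singularities}, Compos. Math. \textbf{152} (2016), 1225--1236.
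\bibitem{odaka} Y. Odaka, \emph{Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.
\bibitem{oai} OpenAI, \emph{Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint, 2026.
\bibitem{xzbound} C. Xu, Z. Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.
\bibitem{xzkaledin} C. Xu, Z. Zhuang, \emph{Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H. Guenancia, arXiv:2606.02401.
\bibitem{zhang} Q. Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties}, J. Reine Angew. Math. \textbf{590} (2006), 131--142.
\end{thebibliography}

\end{document}
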